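\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\bp}{\mathbf p}
\newcommand{\be}{\mathbf e}
\newcommand{\bn}{\mathbf n}
\newcommand{\ba}{\mathbf a}
\newcommand{\sL}{\mathsf L}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Blow-up for the 3D Brinkman-Forchheimer-extended Darcy model]{Finite-time blow-up for the three-dimensional Brinkman-Forchheimer-extended Darcy model with subcubic damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The three-dimensional Brinkman-Forchheimer-extended Darcy (3D BFeD) model is the Navier-Stokes system with the drag $a|u|^{2\alpha}u+b|u|^{2\beta}u$, where $a>0$ and $0\le\beta<\alpha$. Its strong solutions are known to be global when $\alpha>1$. We prove that this threshold is sharp. For every $\alpha<1$, and all values of the viscosity and the coefficients, there is a smooth compactly supported force under which the fluid, initially at rest, reaches infinite velocity in finite time. This covers the classical quadratic Forchheimer law, with periodic or no-slip boundary conditions. The proof follows the scheme of OpenAI's forced Navier-Stokes blow-up. In the first part we build a collapsing vortex that has no stagnation point and feels no net axial drag on any cross-section. In the second part we correct it to all orders.
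\end{abstract}
\maketitle

\section{Introduction}

Slow flow through a saturated porous solid obeys Darcy's law: the velocity is proportional to the pressure gradient. At higher speeds the resistance grows faster than linearly, and Forchheimer's law accounts for this by a drag that is quadratic in the velocity. If the porosity is high, viscous diffusion and convective inertia must be kept as well, which leads to the BFeD model (see, e.g., \cite{Hsu}). We consider it in the general form studied by Markowich, Titi and Trabelsi \cite{MTT},
\begin{equation}\label{sys}
\left\{\begin{aligned}
&\cR(u,p):=\partial_tu-\nu\Delta u+(u\cdot\nabla)u+\nabla p+G(u)=f,\\
&\nabla\cdot u=0,\quad u|_{t=0}=u_0,\qquad G(u)=a|u|^{2\alpha}u+b|u|^{2\beta}u .
\end{aligned}\right.
\end{equation}
Here $\nu,a>0$, $b\in\mathbb R$ and $0\le\beta<\alpha$. The domain is a periodic box, a smooth bounded domain with the no-slip condition, or $\mathbb R^3$. The physical model is $\alpha=\frac12$, $\beta=0$, $b>0$.

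\vskip6pt\noindent
The basic question about \eqref{sys} is how strong the drag must be to keep the flow regular. In $\mathbb R^3$, global strong solutions were obtained for $\alpha\ge\frac54$ in \cite{CJ} and for $\alpha>1$ in \cite{ZWL}. The range $\alpha>1$ is treated in \cite{KZ} for no-slip boundaries, and in \cite{MTT} for the periodic box, where it underlies the analysis of a data assimilation algorithm. For $\alpha=1$, regularity holds in the periodic box if $4a\nu\ge1$ \cite{HR}; see also \cite{Zhou}. For $\alpha<1$, which includes the physical model, there are local existence and robustness results \cite{HRS}, but to our knowledge global regularity has remained open. The blow-up example of \cite{MTT} needs $a<0$, so that the leading nonlinearity supplies energy.

\vskip6pt\noindent
For the undamped equations, OpenAI \cite{OAI} recently constructed a finite-time singularity with a smooth force. Lei and Ren gave an exposition \cite{LR1,LR2} and a simplified proof \cite{LR3}; see \cite{CMZ} for earlier forced singularities with weak dissipation. These results do not decide the question for \eqref{sys}. Moving $G(u)$ into the force makes the force unbounded, and for $\alpha\ge\frac14$ not even bounded in $L^2$.

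\vskip6pt\noindent
We write $\mathbf H$ and $\mathbf V$ for the usual spaces of divergence-free $L^2$ and $H^1$ fields, and $\|\cdot\|_r$ for the $L^r$ norm. A strong solution on $[0,t_1]$ belongs to $C([0,t_1];\mathbf V)\cap L^2(0,t_1;H^2)$. Our main result is the following.

\begin{thm}\label{main}
Let $0\le\beta<\alpha<1$, $\nu,a>0$, $b\in\mathbb R$ and $T_*>0$, and let $\mathcal O\subset\mathbb R^3$ be an open ball. For every sufficiently small $h>0$ there are a force $f\in C_c^\infty(\mathcal O\times(0,\infty))$ and a smooth solution $(u,p)$ of \eqref{sys} on $\mathbb R^3\times[0,T_*)$ with $u_0=0$, supported in a fixed compact subset of $\mathcal O$, such that
\[
\sup_{t<T_*}\|u(t)\|_2^2+\int_0^{T_*}\big(\|\nabla u\|_2^2+\|u\|_{2\alpha+2}^{2\alpha+2}\big)\,dt<\infty
\]
and, as $t\uparrow T_*$,
\[
\|u(t)\|_\infty\asymp(T_*-t)^{-\frac12-h},\qquad \|u(t)\|_3^3\ge c\,(T_*-t)^{-4h}.
\]
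\end{thm}

\noindent
Because the support is compact, the same solution serves for all three types of domain. The Forchheimer coefficient may be arbitrarily large. Together with \cite[Theorem 1.2]{MTT}, this determines the critical exponent of the model.

\begin{thm}\label{sharp}
Let $\nu,a>0$, $b\in\mathbb R$, $0\le\beta<\alpha$ and $\alpha\ne1$. The periodic problem \eqref{sys} has a global strong solution for all $u_0\in\mathbf V$ and $f\in L^\infty(\mathbb R^+;\mathbf H)$ if and only if $\alpha>1$. For $\alpha<1$, global existence fails with $u_0=0$ and a smooth $f$, and it fails in the same way with no-slip boundary conditions.
\end{thm}

\begin{remark}
The case $\alpha=1$ with small $a\nu$ is not decided here, and neither is the unforced problem for $\alpha<1$.
\end{remark}

\noindent
Both theorems follow from a local statement, in which the singular point is $(x,t)=(0,0)$ and $(r,\theta,z)$ are cylindrical coordinates.

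\begin{thm}\label{local}
Let $0\le\beta<\alpha<1$. For every sufficiently small $h>0$ there is $\nu>0$ with the following property. For all $a>0$, $b\in\mathbb R$ and all small $r_0>0$ there is a pair $(u,p)$ with $\nabla\cdot u=0$, smooth on $\{|x|\le r_0,\ -r_0\le t\le0\}\setminus\{(0,0)\}$, such that:
\begin{enumerate}
\item[(i)] $u$ has no zeros, and every derivative of $\cR(u,p)$ is $O((|x|+|t|)^N)$ for every $N$;
\item[(ii)] $\|u(t)\|_\infty\asymp|t|^{-\frac12-h}$ and $\|u(t)\|_3^3\ge c|t|^{-4h}$ as $t\uparrow0$;
\item[(iii)] for $|x|\ge r_0/2$, $u$ equals an axisymmetric divergence-free field $u_B$, defined on the same set as $u$, with $u_{B,\theta}/r>0$ everywhere and $u_{B,z}>0$ on the axis.
\end{enumerate}
\end{thm}

\noindent
The architecture of the proof is due to \cite{OAI}, as presented in \cite{LR1,LR2,LR3}. A slender self-similar vortex solves the equations up to a stress, and the stress is supplied by pulses that grow through the centrifugal instability of \cite{LS} and then decay by viscosity. From those works we take the similarity variables, the stress cone, five radial moments, the Bessel core, the heat exterior, the axial jet, the modulation of the shear, the separation of pulses by an auxiliary variable, and the correction cycle.

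\vskip6pt\noindent
Although the drag is of lower order, it creates two obstacles. First, the axis velocity of the vortices in \cite{LR1,LR3} changes sign. They therefore have a stagnation point, where $G$ is not smooth and the expansion to all orders breaks down. We construct a vortex with no stagnation point. Second, a compactly supported solution satisfies $\int f\,dx=\int G(u)\,dx$. No internal stress can change this balance, so the total drag must be smooth in time up to $T_*$. We impose a sixth moment condition: the axial drag has zero integral over every cross-section. At leading order we meet it with two jets and a symmetry argument, and we then restore it at every order. Since the theorems of \cite{OAI,LR1,LR2,LR3} do not apply as they stand, all steps are proved below.

\section{Proof of Theorem \ref{local}: the leading vortex}

\subsection{Similarity variables and the stress}
Let $h\ge0$ be small, $A=\frac12+h$, $D=\frac12-h$ and $s=r^2/2$. For $t\le0$ and $(z,t)\ne(0,0)$ define $q>0$, $\eta\in[-1,1]$ and $X$ by
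\[
-t=q(1-\eta^2),\qquad z=q^D\eta,\qquad X=s/q .
\]
Put $y=\log X$, $d=1-\eta^2$ and $L=1-2h\eta^2$. For a function $k(X,\eta)$,
\begin{equation}\label{chain}
\begin{aligned}
\partial_t(q^\gamma k)&=q^{\gamma-1}L^{-1}(-\gamma k+D\eta k_\eta+Xk_X),\\
\partial_z(q^\gamma k)&=q^{\gamma-D}L^{-1}(2\gamma\eta k+dk_\eta-2\eta Xk_X).
\end{aligned}
\end{equation}
A \emph{profile} is a smooth triple $(F,U,\Pi)$ on $[0,\infty)\times[-1,1]$ with $F>0$ and $\Pi_X=F^2$. Put $E=\sqrt{2X}F$, $H=2XF$ and $\ell=\partial_y\log H$. The six \emph{moments} are $\Pi$ and
\[
(M,J,K,I,S)=\int_0^X\Big(U,\ UH,\ (U^2+E^2)^\alpha U,\ H,\ U^2-\tfrac12E^2\Big)\,dX' .
\]
The moment $K$ is the axial drag. A profile defines an axisymmetric divergence-free flow, with stream function $\Psi=q^DM$, by
\[
\Omega:=u_\theta/r=q^{-1-h}F,\quad u_z=\partial_s\Psi=q^{-A}U,\quad ru_r=-\partial_z\Psi,\quad p=q^{-2A}\Pi .
\]
Set $V=D\eta+dU$, $W=1-(2D\eta M+dM_\eta)/X$ and
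\begin{equation}\label{N}
\begin{aligned}
N_1&=-h(1-2\eta U)-V\partial_\eta\log H-W\ell,\\
N_2&=-A(1-2\eta U)U-VU_\eta-WU_y+4A\eta\Pi-d\Pi_\eta+\eta E^2 .
\end{aligned}
\end{equation}
By \eqref{chain}, $(\partial_t+u\cdot\nabla)(ru_\theta)=-q^{-1-h}HN_1/L$ and $(\partial_t+u\cdot\nabla)u_z+\partial_zp=-q^{-1-A}N_2/L$. Define $Q=(Q_1,Q_2)$ by $XHQ_1=\int_0^XHN_1$ and $XEQ_2=\int_0^XN_2$. Then
\begin{equation}\label{Qode}
\partial_yQ_1+(1+\ell)Q_1=N_1,
\end{equation}
and the conservation form of the transport terms gives
\begin{equation}\label{Q}
\begin{aligned}
XHQ_1&=-XWH+(1-h)I-D\eta I_\eta-2(D-h)\eta J-dJ_\eta,\\
XEQ_2&=-XWU+D(M-\eta M_\eta)+4h\eta S-dS_\eta+X(4A\eta\Pi-d\Pi_\eta).
\end{aligned}
\end{equation}
No $X$-derivative of the profile occurs in \eqref{Q}. If the drag and $\nu\partial_z^2u$ are omitted, the tangential, that is $(\theta,z)$, part of $\cR(u,p)$ is $-\mathcal DT$, where $\mathcal DT=((\partial_r+\frac2r)T_1,(\partial_r+\frac1r)T_2)$ and
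\[
T=\nu\Omega(\bp-\sigma),\qquad \bp=\frac{XQ}{\nu L},\qquad \sigma=-\frac{(r\partial_r\Omega,\partial_ru_z)}{\Omega}=\Big(2-2\ell,\,-\frac{2U_y}{E}\Big).
\]
We call $T$ the stress and $\sigma$ the shear. Consider the open sets
\begin{align*}
\mathcal B(\bp)&=\{\sigma:\ \bp\cdot\sigma>\max(2\sigma_1,|\sigma|^2),\ (\bp\times\sigma)^2<2\sigma_1|\bp-\sigma|^2\},\\
\mathcal A(\bp)&=\mathcal B(\bp)\cap\{|\sigma|^2>2\sigma_1\}.
\end{align*}
In the disc $|\sigma|^2\le2\sigma_1$, membership of $\mathcal B(\bp)$ means only that $\bp\cdot\sigma>2\sigma_1$. With $\be=\sigma/|\sigma|$ and $c_\sigma=(|\sigma|^2/(2\sigma_1)-1)^{1/2}$, membership of $\mathcal A(\bp)$ means that $|\sigma|^2>2\sigma_1>0$ and $T\cdot\be>c_\sigma|T\cdot\be^\perp|$. Finally, put $\mu=Q_2/Q_1$. On a compact set in $\{X>0\}$ where
\begin{equation}\label{test}
Q_1>0,\quad\sigma_1>0,\quad\sigma_1+\sigma_2\mu>0,\quad(\sigma_1-2)\mu^2-2\sigma_2\mu+\sigma_2^2/\sigma_1<2,
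\end{equation}
we have $\sigma\in\mathcal B(\bp)$ for all small $\nu$. Indeed, the last two inequalities say that $Q\cdot\sigma>0$ and $(Q\times\sigma)^2<2\sigma_1|Q|^2$.

\begin{prop}\label{profile}
Let $0<\alpha<1$. For every small $h>0$ there are $\nu>0$, $0<X_a<X_b$ and a profile with the following properties.
\begin{enumerate}
\item[(P1)] $U(0,\eta)=U_0:=40\eta+41$. In particular $U^2+E^2>0$ everywhere.
\item[(P2)] The profile is the core of Lemma \ref{core} for $X\le X_a$, and a positive multiple of the heat flow \eqref{heat} for $X\ge X_b$. In both regions $T=0$. Moreover $M=J=K=0$ for $X\ge X_b$, and $S,\Pi\to0$ as $X\to\infty$.
\item[(P3)] On $[X_a,X_b]$ we have $|\sigma|^2>2\sigma_1>0$ and $T\cdot\be\ge(c_\sigma+\epsilon_0)|T\cdot\be^\perp|$, for some $\epsilon_0>0$.
\item[(P4)] $q^{1+h}|T|\ge c\,\zeta(X)$, where $\zeta$ is smooth, positive on $(X_a,X_b)$, and of the form $e^{-c/{\rm dist}}$ near each end. Near each end, $q^{1+h}T$ and the difference between the profile and the continued core or heat flow are $O(\zeta^{1-\epsilon})$, with all derivatives, for every $\epsilon>0$.
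\item[(P5)] There are six variations of $(H,U)$, compactly supported in $(X_a,X_b)$, on which the first variations of the six total moments form an invertible matrix for every $\eta$.
\end{enumerate}
\end{prop}

\noindent
The rest of this section proves the proposition. Parameters are fixed in the order in which they are said to be large or small. Smallness of a function includes its first $\eta$-derivative. When a profile is modified, $\Pi(0,\eta)$ is kept fixed.

\subsection{An inviscid profile with zero drag}\label{inviscid}
Here $h=0$, and we aim at \eqref{test} for all $X>1$.

\vskip6pt\noindent\emph{Step 1: the inner part.}
Suppose $U=40\eta+j$ and $M=X(40\eta+\bar j)$, with $j,\bar j\in[-1,41]$ independent of $\eta$. Then $-W=39+\bar j\eta\ge0.05$ for $\eta\ge-0.95$, and $V\le-0.07$ for $\eta\le-0.94$. Choose a polynomial $g$, positive on $[-1,1]$, that is large on $[-1,-0.95]$ and small on $[-0.94,1]$. For all such $j,\bar j$ we then have
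\begin{equation}\label{pos}
V\eta g-W\ell\ge2c_0>0\qquad\text{for }\tfrac14\le\ell\le1 .
\end{equation}
Define $\phi$ by $\phi'=-\eta g\phi$, $\phi(0)=1$. We take
\[
H=P\phi(\eta)H_*(X),\qquad U=k(y)\eta+j(y),\qquad\Pi=-\int_X^\infty F^2,
\]
where $H_*=2X$ for $X\le1$. The slope $\ell(y)$ is smooth and nonincreasing, is less than $1$ for $y>0$, and satisfies
\[
\ell=\tfrac14\ \text{ on }[1,y_1],\qquad\ell=0\ \text{ on }[y_1+1,y_2],\qquad\ell=-\lambda<0\ \text{ on }[y_2+1,\infty).
\]
The function $j$ equals $41$ for $y\le2$ and vanishes for $y\ge y_1$. The function $k$ equals $40$ for $y\le y_1+1$ and vanishes for $y\ge y_2$. With $\mathsf w=\max(1,y-y_1)$, $E_*=H_*/\sqrt{2X}$ and a given $\epsilon>0$, we require
\begin{equation}\label{jk}
\begin{gathered}
-1\le j\le41,\qquad k\ge-\tfrac14,\qquad|j'|+\mathsf w|k'|\le\epsilon,\\
\int_0^\infty(j,k)\,dX=\int_0^\infty(j,k)E_*^{2\alpha}\,dX=0 .
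\end{gathered}
\end{equation}
To achieve this, first lower $j$ slowly to zero. Where $\ell=\frac14$, the two weights are multiples of $e^ydy$ and $e^{(1-\alpha/2)y}dy$. The exponents are distinct and positive, so two bumps placed far enough to the right cancel both integrals with exponentially small amplitudes. Choose $y_1$ beyond them. Then do the same for $k$ and $y_2$. This is possible because $\int^\infty dy/\mathsf w=\infty$, and because the exponents are now $1$ and $1-\alpha>0$.

By \eqref{pos}, $N_1\ge2c_0$ for $y\le y_1$. On $[y_1,y_2]$ we have $N_1\ge(\frac12+kd)\eta^2g$. Hence \eqref{Qode} gives $Q_1\ge c$ for $y\le y_1+1$, and $Q_1\ge c(\eta^2+e^{y_1-y})$ on $[y_1+1,y_2]$. For $y\ge1$ we have $|\Pi|\le E^2$. The last three terms of $N_2$ are $O(|\eta|(|\Pi|+E^2))$, and the others do not depend on $P$. Therefore, on $[0,y_2]$,
\[
|Q_2|\le C|\eta|\,\mathsf wE+O(P^{-1}),\qquad\sigma_2=O(P^{-1}),\qquad|\sigma_2\mu|\le C\epsilon+O(P^{-2}).
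\]
The constants $c,C$ depend only on $g$ and the shape of $\ell$ on $[0,1]$, and the $O$-terms are uniform in $\lambda$. On this interval $\sigma_1\le2$, and $\sigma_1\ge\frac32$ wherever $\sigma_2\ne0$. So \eqref{test} holds on $(0,y_2]$ for $\epsilon$ small and $P$ large.

\begin{lem}\label{moments}
There are bumps $b_1,b_2,b_3$ supported in $\mathcal P=\{1<y<2\}$ with the following property, uniformly for large $P$. Suppose that $(H/P,U)$ is close to $(\phi H_*,U_0)$ on $\mathcal P$. Then any small smooth increments of
\[
(M,\ J/P,\ K/P^{2\alpha},\ I/P,\ S/P^2,\ \Pi/P^2)
\]
beyond $\mathcal P$ can be produced by adding combinations of the $b_i$ to $H/P$ and $U$. The six coefficients are smooth in $\eta$ and of the size of the increments, and the Jacobian matrix is invertible.
\end{lem}
\begin{proof}
The integrands are smooth functions of $(X,H/P,U,P^{-2})$ up to $P^{-2}=0$. At $P^{-2}=0$ and $(\phi H_*,U_0)$, the last three moments do not involve $U$. Their derivatives in $H/P$ have weights proportional to $1,X^{-3/4},X^{-7/4}$. The derivatives of the first three in $U$ have weights proportional to $1,X^{1/4},X^{-\alpha/2}$. For narrow bumps at three distinct points, both blocks are close to generalized Vandermonde matrices, so they are invertible. The inverse function theorem, with $\eta$ as a parameter, concludes the proof.
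\end{proof}

By \eqref{jk}, at $y=y_2$ we have $M=0$ and $K=O(P^{2\alpha-2})$; here we use that $E_*^{2\alpha-2}$ is integrable at the axis. We apply Lemma \ref{moments} to cancel this value of $K$ and the contribution $\int U^2$ to $S$, leaving the other four moments unchanged. The correction to $(H/P,U)$ is $O(P^{-2})$, so \eqref{test} persists. Now $S$ and $\Pi$ are multiples of $\phi^2$ for $y\ge y_2$.

The axis pressure is $\Pi_0=-c_1P^2\phi^2$ with $c_1\ge1$. The axis value of $N_2$ is thus $Z_0=-2c_1P^2\phi^2(1+dg)\eta+O(1)$. We fix $P$ so large that also
\begin{equation}\label{Z0}
|Z_0|\ge2\qquad\text{for }|\eta|\ge\tfrac12 .
\end{equation}

\vskip6pt\noindent\emph{Step 2: two jets.}
For $y\ge y_2+1$ we have $E=c_\lambda\phi\,e^{-(1/2+\lambda)y}$, where $c_\lambda$ has a positive limit as $\lambda\to0$. There we set $U=\rho(\lambda y)E$, with $\rho\in C_c^\infty(0,\infty)$, and take $\lambda$ small.

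Between $y_2$ and the support of $U$ we have $W=1$ and $N_1=\frac12\eta^2g-\ell$. Hence $Q_1\ge c(\eta^2+e^{-y}+\lambda)$, while \eqref{Q} gives $|Q_2|\le C|\eta|ye^{-y/2}$. Therefore
\[
|\mu|\le Cy\min(1,\lambda^{-1/2}e^{-y/2})\le C\log(1/\lambda).
\]
Since $\sigma_2=0$ and $2\le\sigma_1\le2+2\lambda$, \eqref{test} holds there.

From the start of the support of $U$ onward, $e^{-y}$ is exponentially small in $1/\lambda$, and
\[
\frac M{XE}=\int_0^\infty e^{-(1/2-\lambda)x}\rho(\lambda y-\lambda x)\,dx=2\rho+4\lambda(\rho-\rho')+O(\lambda^2).
\]
Thus \eqref{Qode} and \eqref{Q} give
\[
Q_1=(\lambda+\tfrac12\eta^2g)(1+O(\lambda)),\qquad Q_2=2\lambda(\rho-\rho')+\eta^2g\rho+O(\lambda^2+\lambda\eta^2).
\]
So $\mu=2\rho-2\vartheta\rho'+O(\lambda)$, with $\vartheta=\lambda/(\lambda+\frac12\eta^2g)\in(0,1]$, and $\sigma=(2,\rho)+O(\lambda)$. The last inequality in \eqref{test} holds for small $\lambda$ provided that
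\begin{equation}\label{rho}
(\rho^2)'<1+\tfrac74\rho^2 .
\end{equation}
It gives $\rho\mu>-1+O(\lambda)$, so the third inequality holds too.

The extremal solution of \eqref{rho} starting at $\xi_0$ is $\rho^2=\frac47(e^{7(\xi-\xi_0)/4}-1)$. Take it on $(0,1)$ with $\xi_0=0$, and on $(1,\infty)$ with $\xi_0=1$. The values of $\int\rho^2e^{-2\xi}d\xi$ are, respectively,
\[
\tfrac47\big[4(1-e^{-1/4})-\tfrac12(1-e^{-2})\big]>0.258,\qquad2e^{-2}>0.27 .
\]
Multiply each extremal by a constant slightly below $1$, cut it off on the right by a nonincreasing function, and flatten it near $\xi_0$ without increasing its slope. This gives $\rho_1\in C_c^\infty(0,1)$ and $\rho_2\in C_c^\infty(1,\infty)$ satisfying \eqref{rho}, with $m_i:=\int\rho_i^2e^{-2\xi}d\xi>\frac14$.

Let $\rho=x_1\rho_1+x_2\rho_2$. It satisfies \eqref{rho} uniformly for $|x_i|\le1$, and
\[
S(\infty,\eta)=\lambda^{-1}c_\lambda^2\phi^2\big(m_1x_1^2+m_2x_2^2-\tfrac14+O(\lambda)\big),
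\]
where the error is independent of $\eta,x_1,x_2$. Hence $S(\infty,\cdot)=0$ on an ellipse centred at the origin and contained in $(-1,1)^2$. On the other hand,
\[
K(\infty,\eta)=\int(1+\rho^2)^\alpha\rho\,E^{2\alpha+1}dX
\]
is $\phi^{2\alpha+1}$ times an odd continuous function of $(x_1,x_2)$. It therefore vanishes at some point of the ellipse. We fix a small $\lambda<\min(\alpha,\frac14)$ and this point.

\vskip6pt\noindent\emph{Step 3: the remaining moments.}
Beyond the jets, $M$ and $J$ are functions of $\eta$ alone. We cancel them by two bumps in $U$ supported in $X_3<X<2X_3$, where the weights are $1$ and $X^{-\lambda}$. The amplitudes are $O(X_3^{\lambda-1})$. As $X_3\to\infty$, the changes in $\sigma$ and $Q$ tend to zero uniformly. The changes in $K$ and $S$ are $O(X_3^{\lambda-\alpha})$ and $O(X_3^{2\lambda-1})$, and we remove them by Lemma \ref{moments}.

For large $X_3$ we obtain a profile that satisfies \eqref{test} for $X>1$, with a uniform margin for $X\ge2$. For large $X$,
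\begin{equation}\label{tail}
U=M=J=K=0,\qquad I=\phi I_*(X),\qquad I_*'=cX^{-\lambda},
\end{equation}
and $S,\Pi\to0$ at infinity.

From now on $h\in(0,\lambda/2]$ is small and fixed. The moments do not involve $h$, and $Q$ depends continuously on $h$, uniformly in $X$. So \eqref{test} persists, and \eqref{Z0} holds with $1$ in place of $2$. Let $N_1^*(\ell)$ be the value of $N_1$ when $U=U_0$, $M=XU_0$ and $\partial_\eta\log H=-\eta g$. By \eqref{pos}, $N_1^*(\ell)\ge c_0$ for $\frac14\le\ell\le1$.

\subsection{The exterior}
For $0<\nu\le1$ put
\begin{equation}\label{heat}
I^e=\frac1{1-h}\int_0^\infty e^{-x}x^h(X+2\nu d\,x)^{1-h}\,{\rm d}x,\qquad H^e=\partial_XI^e .
\end{equation}
The function $\Gamma^e=q^{-h}H^e$ does not depend on $z$. An integration by parts in $x$ gives $-\partial_t(q^{1-h}I^e)=2\nu(\Gamma^e-s\partial_s\Gamma^e)$. Thus $ru_\theta=\Gamma^e$ is a pure swirl with zero stress, and $\partial_t\Gamma^e=2\nu s\partial_s^2\Gamma^e$.

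Take $X_4$ large, then $\delta$ small, then $X_b$ large. For $X\ge X_4$ redefine $H=I_X$ by
\[
I=I_1+\delta\chi_2I^e,\qquad I_1=\chi_1\phi I_* .
\]
Here $\chi_2(X)$ rises from $0$ to $1$ on $[X_4,2X_4]$, and $\chi_1=\chi(X/X_b)$. The function $\chi(x)$ is nonincreasing, equals $1$ for $x\le\frac12$, equals $e^{-1/(1-x)}$ just below $1$, and vanishes for $x\ge1$. The profile changes little on $[X_4,2X_4]$, and so do $S(\infty,\cdot)$ and $\Pi(\infty,\cdot)$. Since $h<\lambda$, the term $\delta H^e$ dominates where $\chi_1'\ne0$. Hence $H>0$, $\sigma_2=0$ and $2<\sigma_1<3$ for $X\ge2X_4$.

In Subsection \ref{completion} we restore $S(\infty,\cdot)=\Pi(\infty,\cdot)=0$. Granting this, we compute the stress for $X\ge2X_4$. By \eqref{Q} and \eqref{tail}, $T_1$ is linear in $I$ there, and $I^e$ contributes nothing. With $\Theta=X^{-\lambda}(\chi_1+X|\chi_1'|)$, and using $\chi''\ge-C\chi$, we get
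\[
q^hr^2T_1=L^{-1}\big[(1-h+D\eta^2g)I_1-X\partial_XI_1\big]+2\nu(X\partial_X^2I_1-\partial_XI_1)\ge cX\Theta .
\]
Next, $rT_2=\partial_z\int_s^\infty p\,ds'$, and only $I_1$ contributes to $\partial_z(ru_\theta)$. Hence
\[
q^A|rT_2|\le Cq^A\int_s^\infty|\partial_z(ru_\theta)^2|\,\frac{ds'}{s'}\le C\Theta .
\]
So $|T_2|\le CX^{-1/2}T_1$, with $C$ independent of $X_4,\delta,X_b,\nu$. Therefore (P3) and (P4) hold on $[2X_4,X_b]$, with $\zeta=\chi_1$ near $X_b$, and $T=0$ beyond $X_b$.

\subsection{The core}
Let $V_0=D\eta+dU_0$ and $\varkappa=V_0^2/(1+V_0^2)$. Note that $V_0\ge15$ for $|\eta|\le\frac12$. Choose $\psi\ge1$ with $\psi'=-LV_0/(1+V_0^2)$. For a large $\Lambda$, put
\[
X=2\nu Y/\Lambda,\qquad\mathsf d=4-|Y|-{\rm dist}(\eta,[-1,1])/\rho_0,\qquad(Y,\eta)\in\mathbb C^2 .
\]
Here $\rho_0$ is so small that $\psi,\varkappa,1/L$ are holomorphic, and ${\rm Re}\,U_0^2\ge\frac12$, near $\{\mathsf d\ge0\}$.

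\begin{lem}\label{core}
For large $\Lambda$ and $\nu\le\nu(\Lambda)$ there is a solution of $T=0$ of the form
\[
F^c=P\phi e^{\Lambda\psi}\Phi,\qquad U^c=U_0+\Upsilon/\Lambda,\qquad(\Phi,\Upsilon,\Pi^c)|_{Y=0}=(1,0,\Pi_0).
\]
The functions $\Phi,\Upsilon$ are holomorphic on $\{\mathsf d>0\}$ and bounded there uniformly in $\Lambda,\nu$. Moreover $\Phi={\rm J}_1(2\sqrt{\varkappa Y})/\sqrt{\varkappa Y}+O(1/\Lambda)$, where ${\rm J}_1$ is the Bessel function.
\end{lem}
\begin{proof}
The condition $T=0$ reads $2\nu L(XF_{XX}+2F_X)=-FN_1$ and $2\nu L(XU_{XX}+U_X)=-N_2$. By \eqref{N} this becomes
\begin{equation}\label{ck}
Y\Phi_{YY}+2\Phi_Y=-\varkappa\Phi+\Lambda^{-1}\mathcal N_1,\qquad Y\Upsilon_{YY}+\Upsilon_Y=-Z_0/L+\Lambda^{-1}\mathcal N_2 .
\end{equation}
The $\mathcal N_i$ are built from $\mathbf y=(\Phi,\Upsilon,Y\Phi_Y,Y\Upsilon_Y)$ and $\mathbf y_\eta$ by products and averages over $[0,Y]$. Each term has at most one $\eta$-derivative. The coefficients are uniformly bounded for $\nu\le\nu(\Lambda)$, because $e^{2\Lambda\psi}$ occurs only with a factor $\nu$.

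We use weighted norms of Cauchy-Kovalevskaya type, as in \cite{Caf}:
\[
\|k\|=\sup e^{-\mathsf k|Y|}\big(|k|+\mathsf d^{1/2}|k_\eta|\big),\qquad\|k\|'=\sup e^{-\mathsf k|Y|}\mathsf d^{1/2}|k| .
\]
For $i=1,2$, let $\mathsf Sk=(x,Yx_Y)$, where $x(0)=0$ and $x_Y=\int_0^1\xi^{i-1}k(\xi Y)\,d\xi$. This solves $Yx_{YY}+ix_Y=k$. If $|k|\le\omega(|Y|)$ with $\omega$ increasing, both components of $\mathsf Sk$ are at most $\int_0^{|Y|}\omega$. By Cauchy's estimate, $|k_\eta|\le C\|k\|'e^{\mathsf k|Y|}\mathsf d^{-3/2}$. Hence, with $C$ independent of $\mathsf k$,
\begin{equation}\label{S}
\|\mathsf Sk\|\le C\mathsf k^{-1}\|k\|,\qquad\|\mathsf Sk\|\le C\|k\|' .
\end{equation}
The $\mathcal N_i$ are Lipschitz from $\|\cdot\|$ to $\|\cdot\|'$ on bounded sets. Taking first $\mathsf k$ and then $\Lambda$ large, we solve \eqref{ck} by contraction. The solution is within $O(1/\Lambda)$ of the one with $\mathcal N_i=0$, whose first component is the stated Bessel function.
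\end{proof}

Let $X_a=4\nu/\Lambda$, which corresponds to $Y=2$. For $0\le Y\le3$ we have $\Phi\ge c$, and \eqref{N} gives
\begin{equation}\label{N1core}
N_1=N_1^*(1)+\Lambda L\varkappa+O(|V_0|+\Lambda^{-1})\ge\tfrac12c_0+0.9\,\Lambda L\varkappa,\qquad N_2=Z_0+O(\Lambda^{-1}).
\end{equation}
The core shear $\sigma^c$ equals $\bp$, so $\sigma_1^c>0$ for $Y>0$. At $X_a$ we have $\sigma^c_1>2$ for $|\eta|\le\frac12$, because $(Y\Phi)_Y={\rm J}_0(2\sqrt{2\varkappa})+O(1/\Lambda)<0$. For $|\eta|\ge\frac12$, \eqref{Z0} shows that $|\sigma_2^c|\to\infty$ as $\nu\to0$. Thus $|\sigma^c|^2>2\sigma_1^c>0$ at $X_a$ for all $\eta$. We now join the core to the profile of Subsection \ref{inviscid}.

\vskip6pt\noindent\emph{Step 1: turning on the stress.}
On a short interval $[X_a,X_a+w]$ set $\partial_X(F,U)=(1-\zeta)\partial_X(F^c,U^c)$. Here $\zeta$ is smooth, increases from $0$ to $1$ on this interval, and equals $e^{-1/(X-X_a)}$ near $X_a$. The profile and its moments differ from those of the core by $O(w\zeta)$. By \eqref{Q},
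\[
\sigma=(1-\zeta)\frac{F^c}{F}\sigma^c,\qquad\bp-\sigma=\zeta\,(\sigma^c+O(w)).
\]
For small $w$, this gives $\sigma\in\mathcal B(\bp)$ where $0<\zeta<1$, and (P3) and (P4) near $X_a$.

\vskip6pt\noindent\emph{Step 2: lowering the swirl.}
Keep $F$ and $U$ independent of $X$ from $X_a+w$ to $C\nu$. The estimates \eqref{N1core} remain true, and $\ell\le1$. By \eqref{Qode}, $Q_1\ge c_0/4$, so $\bp_1>2$ for $X\ge C\nu/2$ if $C$ is large. For $|\eta|\le\frac12$ and $X\ge X_a$,
\[
\partial_y\bp_1=\frac{XN_1}{\nu L}-\ell\bp_1\ge3-\bp_1,
\]
so $\bp_1$ stays above $2$. For $|\eta|\ge\frac12$ we have $\bp_2\ne0$ up to $C\nu$, by \eqref{N1core}.

Beyond $C\nu$, keep $U$ and $\Phi$ frozen and set $F=P\phi\,(e^{\Lambda\psi}\Phi)^{\vartheta(y)}$. Let $\vartheta$ decrease from $1$ to $0$ so slowly that $\frac14\le\ell\le1$. Then
\[
N_1=N_1^*(\ell)+\vartheta\big(\Lambda L\varkappa+O(|V_0|)\big)+O(\Lambda^{-1})\ge\tfrac12c_0,
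\]
so $\bp_1>2$ persists. This transition ends at some $X\le C(\Lambda)\nu<1$. From there to $X=2$ we use the function $F$ of Subsection \ref{inviscid}, with $U$ still frozen. Again $\bp_1>2$.

\vskip6pt\noindent\emph{Step 3: making the shear positive.}
At every point with $X_a\le X\le2$, either $\bp_1>2$ or $\bp_2\ne0$. A partition of unity gives a smooth $\mathsf t(X,\eta)$ with $\bp\cdot(1,\mathsf t)>2$, equal to $\sigma_2^c/\sigma_1^c$ on $[X_a,X_a+w]$ and to $0$ for $X\ge C\nu$. Then $\sigma=\sigma_1(1,\mathsf t)$ on $[X_a,2]$, with $\sigma_1\ge0$. The zeros of $\sigma_1$ lie in $[X_a+w,1]$, and $\sigma_1(1+\mathsf t^2)<2$ on a slightly larger interval.

Add to $\sigma_1$ a small bump that is supported in the larger interval and positive on the smaller one. Keep $\mathsf t$ fixed and recompute $F,U$ from the shear. On that interval the shear now lies in the disc and $\bp\cdot\sigma>2\sigma_1$. Hence $\sigma\in\mathcal B(\bp)$ on $(X_a,2]$.

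At $X=2$, the profile and its six moments are as close as we wish to those of Subsection \ref{inviscid}, once $\Lambda$ is large and $\nu$ and the bump are small. We cut off the remaining difference in $(F,U)$ on $2\le X\le e$.

\subsection{Completion of the profile}\label{completion}
Use Lemma \ref{moments} to undo the changes that the core made in $M,J,K,I$, and to restore $S(\infty,\cdot)=\Pi(\infty,\cdot)=0$. All changes on $[2,2X_4]$ are small, so \eqref{test} holds there with a margin independent of $\nu$. For small $\nu$ we thus have $\sigma\in\mathcal B(\bp)$ on $(X_a,X_b)$, and $\sigma\in\mathcal A(\bp)$ near both ends.

To pass from $\mathcal B$ to $\mathcal A$ we use the loop lemma of convex integration \cite{Gro,DMN}, which reads as follows. Let $\mathcal A_x$ be the fibres of an open set with a smooth section $\beta_x$. Let $\sigma_x$ be smooth and lie in the convex hull of the component of $\mathcal A_x$ that contains $\beta_x$. Suppose that $\beta_x=\sigma_x$ near a compact set. Then there is a smooth family of loops in $\mathcal A_x$ with mean $\sigma_x$, and these loops are constant near that set.

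We check the hypotheses. If $\sigma\in\mathcal B(\bp)$ and $0<\kappa\le1$, then $|\bp-\kappa\sigma|\ge|\bp-\sigma|$, so $\kappa\sigma\in\mathcal B(\bp)$. The open arc $\{|\sigma|^2=2\sigma_1,\ \bp\cdot\sigma>2\sigma_1\}$ lies in $\mathcal B(\bp)$, so it has a connected outer collar in $\mathcal A(\bp)$. Hence $\{\kappa\ge1:\kappa\sigma\in\mathcal A(\bp)\}$ is a nonempty interval, and a partition of unity gives a section $\kappa\sigma$ with $\kappa=1$ near the ends. If $\sigma$ is outside the disc, it lies in the component of this section. If $\sigma$ is in the disc, that component contains the collar. In that case, extend slightly the chord through $\sigma$ parallel to the line $\bp\cdot\sigma=2\sigma_1$; both of its ends lie in the collar.

Let $(\mathsf a,\mathsf b)(X,\eta,\cdot)$ be the zero-mean periodic primitive of the loop minus $\sigma$. For large $N$, replace $F$ and $U$ by
\[
F\exp\Big(-\frac{\mathsf a(X,\eta,Ny)}{2N}\Big),\qquad U-\frac{E\,\mathsf b(X,\eta,Ny)}{2N}.
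\]
The new shear is within $O(1/N)$ of the loop. The profile, the moments and their $\eta$-derivatives change by $O(1/N)$, and so does $\bp$, by \eqref{Q}. A last application of Lemma \ref{moments}, of size $O(1/N)$, restores the six total moments. Nothing has changed near the ends or outside $(X_a,X_b)$, and now $\sigma\in\mathcal A(\bp)$ throughout $(X_a,X_b)$. Compactness gives (P3) and (P4), and Lemma \ref{moments} gives (P5). This proves Proposition \ref{profile}.

\section{Proof of Theorem \ref{local}: removal of the residual}

Fix the profile with $h\le\min\{\frac{1-\alpha}4,\alpha-\beta\}$. Let $(u^0,p^0)$ be its flow, with angular velocity $\Omega$. We call $\{X_a\le X\le X_b\}$ the annulus. The auxiliary letters of Subsections \ref{inviscid}--\ref{completion} are now reused. We work with small $q$, and may shrink its range at each stage. A function is \emph{flat} if all its derivatives are $O(q^N)$ for every $N$.

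\subsection{Scales and function classes}
Chart $n$ is the region $q_n/2<q<2q_n$, where $q_n=2^{-n}$. There we put
\[
\ve=q_n^h,\qquad(R,Z,\tau)=(r/q_n^{1/2},\ z/q_n^D,\ t/q_n).
\]
We measure length in units of $q_n^{1/2}$, velocity in units of $q_n^{-A}$, and everything else in the induced units.

Fields may depend on an additional variable $\vartheta$, which at the end is set equal to $t+r^\varrho$, with $\varrho=2+\frac74h$. Writing $v=\vartheta/q_n^{1+h}$, we therefore use the commuting derivatives
\begin{equation}\label{der}
\partial_t=\partial_v+\ve\partial_\tau,\qquad\partial_r=\partial_R+\ve^{-1/8}\varrho R^{\varrho-1}\partial_v,\qquad\partial_z=\ve\partial_Z .
\end{equation}
In these units
\begin{equation}\label{res}
\cR(u,p)=\partial_tu+(u\cdot\nabla)u+\nabla p-\ve\nu\Delta u+\ve\delta_nG_n(u),
\end{equation}
where $\delta_n=q_n^{1-2A\alpha}\le\ve^2$ and $G_n(u)=a|u|^{2\alpha}u+q_n^{2A(\alpha-\beta)}b|u|^{2\beta}u$. The last coefficient is $O(\ve)$. By (P1), $G_n$ is uniformly smooth near the values of $u^0$ on $\{X\le X_b\}$.

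Choose a partition $\sum_B\chi_B^2=1$ of the annulus. Each $\chi_B$ is a dyadic cutoff in $q$, supported in a chart $n$, times a cutoff to a box $B$ of side comparable to $n^{-4}$ in $(R,Z,\tau)$. Each support meets boundedly many others. A \emph{label} is a pair $(B,\pm)$. Colour the labels with finitely many colours, so that distinct labels whose supports meet have different colours.

Define integers $i_n$ by $2^{-i_n}\le n^2q_n^{1+h}<2^{1-i_n}$; then $0\le i_{n+1}-i_n\le2$ for large $n$. Choose a number $x_c$ for each colour, with $2^jx_c\ne x_{c'}$ mod $1$ for $c\ne c'$ and $j=0,1,2$. The \emph{slot} of a label of colour $c$ in chart $n$ is
\[
\{\vartheta:\ {\rm dist}(2^{i_n}\vartheta-x_c,\mathbb Z)\le\epsilon_1\}.
\]
For small $\epsilon_1$, distinct labels whose supports meet have disjoint slots. On each component of a slot we measure $v$ from the midpoint, so that $|v|\le\sL$ with $\sL\asymp n^2$.

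In chart $n$, all fields will have period $2^{-i_{n-1}}$ in $\vartheta$. Vectors are expressed in the cylindrical frame. We write $\bar k$ for the average in $\theta$, $\av k$ for the average in $\theta$ and $\vartheta$, and $k^\circ=\bar k-\av k$.

The notation $k\lesssim\omega$ means that, for every $\epsilon>0$, each derivative of $k$ in $(R,Z,\tau,v)$, of any order, is at most $C(\ve\zeta)^{-\epsilon}\omega$, uniformly in charts and labels. Powers of $n$ are thus harmless. Let $\cM^\mu$ be the class of axisymmetric $k$ supported in the annulus with $k\lesssim\ve^\mu\zeta$. Let $\cS^\mu$ be the class of functions of $(z,t)$ whose chart derivatives are all $O(\ve^{\mu-\epsilon})$ for every $\epsilon>0$. By (P4),
\begin{equation}\label{T}
T\in\cM^1,\qquad|T|\ge c\,\ve\zeta .
\end{equation}
The zero-mean primitive $\partial_v^{-1}$ preserves $\cM^\mu$. Like all the operations below, it is the chart form of an operation in physical units, so it is consistent on overlaps.

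\begin{lem}\label{radial}
Let $k\in\cM^\mu$ and $\int\av k\,dR\in\cS^{\mu'}$, with $\mu\le\mu'\le\mu+1$. Then $k=\partial_rk_1+\cM^{\mu'}$ for some $k_1\in\cM^\mu$. If $k$ is independent of $\vartheta$, or has zero average, the same is true of $k_1$.
\end{lem}
\begin{proof}
Subtract from $\av k$ a bump in $X$ with the same integral, and integrate in $R$. The weight $\zeta$ is preserved because it is monotone near each end. The function $\ve^{1/8}(\varrho R^{\varrho-1})^{-1}\partial_v^{-1}k^\circ$ is a primitive of $k^\circ$ up to a zero-average error in $\cM^{\mu+1/8}$. Repeat this eight times.
\end{proof}

\subsection{The drag in the core and in the exterior}
Pulses are available only in the annulus, so elsewhere we solve the equations to all orders directly.

\begin{lem}\label{background}
Near the origin there is an axisymmetric divergence-free flow $(u_B,p_B)$ with the following properties. On $\{X\le X_b\}$, its angular velocity, stream function and pressure differ from those of $(u^0,p^0)$ by $O(\ve^2)$, with all chart derivatives, and
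\[
\cR(u_B,p_B)=(\cM^2,\ -\mathcal DT+\cM^3)+{\rm flat},
\]
where the radial and tangential parts are listed in that order. For $X\ge X_b$ it is a pure swirl independent of $z$, with $ru_{B,\theta}\asymp s^{-h}$, whose residual is $O(s^N)$ with all derivatives, for every $N$. Finally, $\int_0^\infty(u_{B,z}^2+p_B)R\,dR\in\cS^2$.
\end{lem}
\begin{proof}
In the core, expand $\Phi,\Upsilon,\Pi$ in powers $q^\gamma$. Here $\gamma$ runs over the discrete semigroup generated by $2h$, $1-2A\alpha$ and $1-2A\beta$, and every positive $\gamma$ is at least $2h$. Axial viscosity has relative order $q^{2h}$, and so have the terms of the radial equation other than $\partial_rp-r\Omega^2$. The two drag terms have relative orders $q^{1-2A\alpha}$ and $q^{1-2A\beta}$. Since ${\rm Re}\,((U^c)^2+2X(F^c)^2)>0$ on $\{\mathsf d>0\}$, their expansions have holomorphic coefficients. This is where the absence of a stagnation point is essential.

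We give the coefficients of positive order zero values on the axis. At order $\gamma$, the radial equation expresses the pressure coefficient as an integral of the $\Phi$ coefficient plus known terms. The other two equations are a linear system of the type \eqref{ck}, with a known source holomorphic on $\{\mathsf d>1\}$. By \eqref{chain}, $\gamma$ enters only the terms with no $\eta$-derivative of the unknown. The terms with an $\eta$-derivative have coefficients $O(1/\Lambda)$, independently of $\gamma$.

Apply \eqref{S} on $\{\mathsf d>1+\epsilon\}$, with $\mathsf d-1-\epsilon$ in place of $\mathsf d$ and with $\mathsf k$ large depending on $\gamma$. We get a contraction, for a single large $\Lambda$ that we may assume was chosen in Lemma \ref{core}. Letting $\epsilon\to0$ and using uniqueness, we obtain a solution on $\{\mathsf d>1\}$, so the induction continues. Borel summation of the series for $\Omega,\Psi,p$, with cutoffs in $q$, gives a flow whose residual is flat on $X\le1.4X_a$.

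In the exterior, let $ru_\theta=\sum s^{\gamma-h}k_\gamma(x)$ with $x=-t/s\ge0$, starting from the heat flow, which is positive. The angular equation gives, at each order, an equation
\[
2\nu x^2k''+(1+c_1x)k'+c_2k=k_*
\]
with constants $c_1,c_2$ and a known smooth $k_*$. It has a formal power series solution, so by Borel's lemma we may assume that $k_*$ vanishes to infinite order at $0$. Solve with zero data at $x=\epsilon$. Where $1+c_1x\ge\frac12$ we have $|k'(x)|\le2\sup_{[\epsilon,x]}|k_*-c_2k|$. Letting $\epsilon\to0$ gives a solution that vanishes to infinite order at $0$, and it extends to $[0,\infty)$. Sum the series with cutoffs supported in $s\le1$, and put $p=-\int_s^\infty(u_\theta/r)^2ds'$. For $X\ge X_b/2$ the residual is $O(s^N)$ for every $N$, and the pressure correction satisfies $|\partial_t^j\delta p|\le C_js^{-1-j}$.

Add these two corrections of $(\Omega,\Psi,p)$ to the leading flow, multiplied by cutoffs in $X$ that equal $1$ near $[0,X_a]$ and near $[X_b,\infty)$, respectively. In the annulus, the radial and tangential equations have leading orders $1$ and $\ve$, and all new terms are smaller by $\ve^2$. Near either end, subtract the flat residual of the summed flow. Every remaining term then contains a difference from (P4), which supplies the weight $\zeta$. In the last integral, the leading flow contributes $S(\infty,\cdot)=0$ and the corrections contribute $O(n\ve^2)$.
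\end{proof}

\subsection{Pulses}
Fix $\varsigma_*$ so large that $c_\sigma\sqrt{1+\varsigma_*^2}/\varsigma_*<c_\sigma+\epsilon_0/2$ on the annulus. Given a label $(B,\pm)$, let $R_B,\Omega_B,\sigma_B,\be,c_\sigma$ be the values at one point of the annulus in the support of $\chi_B$. For $|v|\le\sL$ put
\[
\varsigma=\pm\varsigma_*\Big(1+\frac v{2\sL}\Big),\quad\lambda(v)=\frac{2\Omega_Bc_\sigma\,\be\cdot e_\theta}{\sqrt{1+\varsigma^2}},\quad\mathsf E(v)=\exp\int_0^v\big(\lambda-\nu\kappa^2(1+\varsigma^2)\big).
\]
We choose $\kappa>0$ so that the integrand vanishes at $v=0$. Its derivative is comparable to $-1/\sL$, and so
\begin{equation}\label{gauss}
e^{-Cv^2/\sL}\le\mathsf E(v)\le e^{-cv^2/\sL}.
\end{equation}
Define constants $k_1,k_2$ by
\[
(k_1/R_B,k_2)=\kappa\Big(\be^\perp\pm\frac{\varsigma_*}{2\sL\Omega_B|\sigma_B|}\be\Big),
\]
and change $k_1$ by $O(\ve^{1/2})$ so that $\ve^{-1/2}k_1$ is a nonzero integer. With $\omega=k_1\Omega+k_2u^0_z$, the phase of the label is
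\[
\varphi=\ve^{-1/2}\Big(k_1\theta+\frac{k_2Z}\ve\pm\kappa\varsigma_*R-v\omega+\ve^{-1/8}\int_{R_B}^R\varrho R'^{\varrho-1}\omega\,dR'\Big).
\]
The last term cancels the large part of $\partial_r(v\omega)$. So $\bn:=\ve^{1/2}\nabla\varphi$ has radial component $\pm\kappa\varsigma_*-v\omega_R$. On the box, $\omega_R=\mp\kappa\varsigma_*/(2\sL)+O(\sL^{-2})$. Therefore
\begin{equation}\label{phase}
\bn=\kappa(\varsigma e_r+\be^\perp)+O(\sL^{-1}),\quad\partial_v\bn=O(\sL^{-1}),\quad(\partial_t+u_B\cdot\nabla)\varphi\lesssim\ve^{3/8},
\end{equation}
and $\bn\lesssim1$.

Let $\cW^\mu$ consist of the sums over labels of amplitudes $\ba(R,Z,\tau,\vartheta,\varphi)$ with the following properties. They are $2\pi$-periodic with zero mean in $\varphi$. They are supported in ${\rm supp}\,\chi_B$ times the slot. They satisfy $\ba\lesssim\ve^\mu\zeta^{1/2}\mathsf E$, where $\varphi$ is treated as one more independent variable. Terms with different labels have disjoint supports, and averaging in $\theta$ is the same as averaging in $\varphi$. Hence
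\[
\cW^\mu\cW^{\mu'}\subset\cW^{\mu+\mu'}+\cM^{\mu+\mu'},\qquad\cM^\mu\cW^{\mu'}\subset\cW^{\mu+\mu'}.
\]
A \emph{pulse of order $\mu$} is a pair $(\ba,\pi)\in\cW^\mu\times\cW^{\mu+1/2}$ with $\bn\cdot\ba=0$. We put
\[
\mathcal L(\ba,\pi)=\partial_v\ba+\mathsf K\ba-\nu|\bn|^2\partial_\varphi^2\ba+\ve^{-1/2}\bn\,\partial_\varphi\pi,\qquad\mathsf K\ba=-2\Omega\ba_\theta e_r+\Omega\ba_r(2e_\theta-\sigma).
\]

\begin{lem}\label{pulse}
{\rm(a)} For each $\mathbf f\in\cW^\mu$ there is a pulse of order $\mu$ with $\mathcal L(\ba,\pi)=\mathbf f+{\rm flat}$.

{\rm(b)} There is a pulse $(\ba^0,\pi^0)$ of order $\frac12$ with $\mathcal L(\ba^0,\pi^0)$ flat and $\av{\ba^0_r\ba^0_{\rm tan}}=T$.

{\rm(c)} For each tangential $\Sigma\in\cM^{\mu+1/2}$ independent of $\vartheta$, there is a pulse of order $\mu$ with $\mathcal L(\ba,\pi)$ flat and $\av{\ba^0_r\ba_{\rm tan}+\ba_r\ba^0_{\rm tan}}=\Sigma$.
\end{lem}
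\begin{proof}
Expand in Fourier series in $\varphi$. For the mode $j\ne0$, the component of the equation along $\bn$ gives the pressure:
\[
ij\ve^{-1/2}|\bn|^2\pi=\bn\cdot(\mathbf f-\mathsf K\ba)+\partial_v\bn\cdot\ba .
\]
What remains is an ODE in $v$ on the plane $\bn^\perp$. Freeze the coefficients and write $\ba=x(e_r-\varsigma\be^\perp)+y\be$. The projection of $-\mathsf K$ then maps $(x,y)$ to
\[
2\Omega_B(\be\cdot e_\theta)\big(y/(1+\varsigma^2),\ c_\sigma^2x\big).
\]
Its eigenvalues are $\lambda$ and $-\lambda$, and the growing eigenvector is $\mathbf b=e_r-\varsigma\be^\perp+c_\sigma\sqrt{1+\varsigma^2}\,\be$. Use the projections of the two eigenvectors on $\bn^\perp$ as a basis. By \eqref{phase}, the matrix of the exact ODE is
\[
{\rm diag}(\lambda,-\lambda)-\nu j^2|\bn|^2+O(\sL^{-1}),
\]
with an error independent of $j$. So the propagator from $v'$ to $v\ge v'$ has norm at most $C\mathsf E(v)/\mathsf E(v')$.

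For (a), solve with zero data at $v=-\sL$ on each component of the slot. Duhamel's formula gives the required bound. Derivatives cost only powers of $\sL$ and $j$, and the Fourier coefficients of $\mathbf f$ decay rapidly in $j$. Multiply the solution by $\chi(v/\sL)$, where $\chi\in C_c^\infty(-1,1)$ equals $1$ on $[-\frac12,\frac12]$. By \eqref{gauss} the error contains a factor $e^{-cn^2}$, so it is flat.

For (b), let $\mathbf h_\pm$ be the real homogeneous solution with $j=1$ whose coordinates $(z_1,z_2)$ equal $(\mathsf E(-\sL),0)$ at $v=-\sL$. The ratio $\xi=z_2/z_1$ satisfies $\xi'=-2\lambda\xi+O(\sL^{-1})(1+\xi^2)$. Hence $\xi=O(\sL^{-1})$, $z_1\asymp\mathsf E$ and $\mathbf h_\pm=z_1(\mathbf b+O(\sL^{-1}))$. Put $\mathbf g_\pm=\chi(v/\sL)\mathbf h_\pm\cos\varphi$. By \eqref{gauss},
\[
\mathbf C_\pm:=\av{\mathbf g_{\pm,r}\,\mathbf g_{\pm,\rm tan}}=m_\pm\Big(c_\sigma\sqrt{1+\varsigma_*^2}\,\be\mp\varsigma_*\be^\perp+O(\sL^{-1/2})\Big),\qquad m_\pm\asymp\sL^{-1/2}.
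\]
By (P3) and the choice of $\varsigma_*$, on the box we have $T=y_+\mathbf C_++y_-\mathbf C_-$ with $y_\pm\asymp\sL^{1/2}|T|$. By \eqref{T}, $y_\pm^{1/2}\lesssim(\ve\zeta)^{1/2}$ and $y_\pm^{-1/2}\lesssim(\ve\zeta)^{-1/2}$. We take $\ba^0=\sum\chi_By_\pm^{1/2}\mathbf g_\pm$, with the corresponding pressure.

For (c), write $\Sigma=y'_+\mathbf C_++y'_-\mathbf C_-$ and take $\ba=\frac12\sum\chi_By'_\pm y_\pm^{-1/2}\mathbf g_\pm$.
\end{proof}

To \emph{add a pulse} $(\ba,\pi)$ of order $\mu$, with Fourier coefficients $\ba_j$, means to add $\pi$ to the pressure and
\[
\delta w={\rm curl}\sum_{j\ne0}\frac{i\ve^{1/2}\,\bn\times\ba_j}{j|\bn|^2}e^{ij\varphi}=\ba+\cW^{\mu+3/8}
\]
to the velocity. A \emph{mean correction of order $\mu$} is a field $\delta m=(-\partial_z\Psi'/R,\ m',\ \partial_r\Psi'/R)$ with $\Psi',m'\in\cM^\mu$ and $\partial_r\Psi'\in\cM^\mu$. Its radial part lies in $\cM^{\mu+1}$. Both types of correction are divergence-free.

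\subsection{The four defects}
Consider $u=u_B+m+w$, where $m$ is a mean correction of order $\frac78$ and $w$ comes from a pulse of order $\frac12$. Let $p-p_B$ be supported in the annulus. Suppose that on $\{X\le X_b\}$ we have $\cR(u,p)=\cE+{\rm flat}$, where $\cE=\cE^w+\bar\cE$ lies in some $\cW^\mu+\cM^{\mu'}$. The \emph{defects} are
\begin{align*}
d_1&=\int\av{\cE_r}\,dR,&d_2&=\ve^{-1}\int\av{\cE_\theta}R^2dR,\\
d_3&=\int\av{u_z^2+p+\tfrac12R\cE_r}R\,dR,&d_4&=\int\av{G_n(u)_z}R\,dR,
\end{align*}
with integrals over $(0,\infty)$. We average \eqref{res} in conservation form and use $\int\av{u_z}R\,dR=0$. Modulo flat terms, this gives
\begin{equation}\label{axial}
\int\av{\cE_z}R\,dR=\ve\partial_Z\Big(d_3-\frac12\int\av{\cE_r}R^2dR\Big)+\ve\delta_nd_4 .
\end{equation}
The last term is not a derivative in $Z$, which is why $d_4$ has to be controlled separately. In the same way, any correction changes $d_2$, modulo flat terms, by
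\begin{equation}\label{angular}
\int\Big[(\partial_\tau-\nu\ve^2\partial_Z^2)\,\delta\av{u_\theta}+\partial_Z\,\delta\av{u_\theta u_z}+\delta_n\,\delta\av{G_n(u)_\theta}\Big]R^2dR .
\end{equation}

\begin{lem}\label{effect}
{\rm(a)} Adding a pulse of order $\mu\ge\frac12$ changes the residual by
\[
\mathcal L(\ba,\pi)+\cW^{\mu+3/8}+{\rm div}\,\Xi+\cM^{\mu+7/2},
\]
where $\Xi=\overline{w\otimes\delta w+\delta w\otimes w+\delta w\otimes\delta w}\in\cM^{\mu+1/2}$. It changes the defects by $\cS^{\mu+1/2}$.

{\rm(b)} Adding a mean correction of order $\mu\ge\frac78$ changes the residual by
\[
(-2\Omega\,\delta m_\theta,\ \partial_v\delta m_\theta,\ \partial_v\delta m_z)+\cM^{\mu+3/4}+\cW^\mu,
\]
and the defects by $(-\dot\Pi,\ \partial_\tau\dot I+\partial_Z\dot J,\ \dot S,\ a\dot K)+\cS^{\mu+3/4}$. Here $\dot\Pi,\dot I,\dot J,\dot S,\dot K$ are the first variations, at $u^0$ in the direction $\av{\delta m}$, of the integrals against $R\,dR$ of
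\[
u_\theta^2/R^2,\quad Ru_\theta,\quad Ru_\theta u_z,\quad u_z^2-\tfrac12u_\theta^2,\quad(u_\theta^2+u_z^2)^\alpha u_z .
\]
\end{lem}
\begin{proof}
(a) The principal part of the linearization at $u_B$ is $\mathcal L$. We go through the other terms. The transport of the phase gains $\ve^{3/8}$, by \eqref{phase}. The curl remainder, the gradient of the pressure amplitude, and the viscous terms with at most one $\varphi$-derivative gain $\ve^{1/2-1/8}$. Slow transport and the remaining entries of $\nabla u_B$ gain $\ve^{7/8}$. Interactions with $m$ gain $\ve^{7/8-1/2}$.

If $w'\in\cW^{\mu'}$ is divergence-free, then $w'\cdot\nabla\varphi\in\cW^{\mu'-1/8}$. So the quadratic wave terms also gain $\ve^{3/8}$, and their average in $\theta$ is ${\rm div}\,\Xi$.

By Taylor's formula, $G_n(u+\delta w)-G_n(u)$ equals $DG_n(u_B+m)\delta w$ plus terms containing a further factor $w$ or $\delta w$. The first term has zero average in $\theta$. Hence the difference lies in $\cW^\mu+\cM^{\mu+1/2}$, and in \eqref{res} it is multiplied by $\ve\delta_n\le\ve^3$. Averaging in $\vartheta$ removes the loss $\ve^{-1/8}$ from $\partial_r$. The claim on the defects now follows from their definition and \eqref{angular}.

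(b) Radial mean velocities and axial derivatives carry a factor $\ve$, so the mean transport terms gain $\ve^{7/8}$. The centrifugal term differs from $-2\Omega\,\delta m_\theta$ by $\cM^{\mu+7/8}$. Viscosity gains $\ve^{1-2/8}$, and the drag gains $\ve^3$. The largest wave term is $\delta m\cdot\nabla w\in\cW^\mu$. For the defects, use their definition and \eqref{angular}. In $d_4$, the term linear in $w$ averages to zero and the coefficient of $b$ is $O(\ve)$.
\end{proof}

\subsection{The iteration}
For $\gamma=\frac14,\frac12,\frac34,\dots$ we construct flows of the above form such that
\begin{equation}\label{H}
w-\ba^0\in\cW^{3/4},\quad\cE^w\in\cW^{1/2+\gamma},\quad\bar\cE\in\cM^{1+\gamma},\quad d_1,\dots,d_4\in\cS^{1+\gamma}.
\end{equation}
Assume \eqref{H} for some $\gamma\ge\frac14$. We make five corrections, recomputing $\cE$ and the defects after each by Lemma \ref{effect}.

\vskip6pt\noindent\emph{Step 1: the wave residual.}
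Add the pulse of Lemma \ref{pulse}(a) with $\mathbf f=-\cE^w$. Then
\begin{equation}\label{after1}
\cE^w\in\cW^{7/8+\gamma},\quad\cE^\circ\in\cM^{7/8+\gamma},\quad\av\cE\in\cM^{1+\gamma},\quad d_i\in\cS^{1+\gamma}.
\end{equation}

\vskip6pt\noindent\emph{Step 2: the averaged tangential residual.}
By the definition of $d_2$ and by \eqref{axial}, the integrals of $R^2\av{\cE_\theta}$ and $R\av{\cE_z}$ lie in $\cS^{2+\gamma}$. Lemma \ref{radial} gives $\av\cE_{\rm tan}=-\mathcal D\Sigma+\cM^{2+\gamma}$, with $\Sigma\in\cM^{1+\gamma}$ independent of $\vartheta$. Add the pulse of Lemma \ref{pulse}(c), which has order $\frac12+\gamma\ge\frac34$.

Since $w-\ba^0\in\cW^{3/4}$, the $(r\theta,rz)$ entries of $\av\Xi$ are $\Sigma+\cM^{5/4+\gamma}$. The other entries enter the tangential divergence only through $\ve\partial_Z$. So \eqref{after1} still holds, and
\begin{equation}\label{after2}
\av\cE_{\rm tan}\in\cM^{5/4+\gamma}.
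\end{equation}

\vskip6pt\noindent\emph{Step 3: the fluctuating tangential residual.}
Take $m'=-\partial_v^{-1}\cE^\circ_\theta$. By Lemma \ref{radial}, take $\Psi'$ of zero average with $\partial_r\Psi'=-R\,\partial_v^{-1}\cE_z^\circ+\cM^{15/8+\gamma}$. This is a mean correction of order $\frac78+\gamma$ with $\av{\delta m}=0$. After adding it, \eqref{after1} still holds and $\bar\cE_{\rm tan}\in\cM^{5/4+\gamma}$.

\vskip6pt\noindent\emph{Step 4: the defects.}
Let $\mathfrak m(z,t)=\int\av{\cE_\theta}r^2dr$ in physical units, so that $\mathfrak m=q_n^{-h}d_2$ in chart $n$. Put
\[
\mathfrak n(z,t)=\int_0^1\mathfrak m(\xi^Dz,\xi t)\,\xi^Dd\xi,\qquad\text{so that}\qquad\partial_t(t\mathfrak n)+\partial_z(Dz\mathfrak n)=\mathfrak m .
\]
The dilation in the integral multiplies $q$ by $\xi$ and fixes $\eta$. Hence $\mathfrak n$ obeys the same bounds as $\mathfrak m$. The chart forms of $-t\mathfrak n$ and $-Dz\mathfrak n$ are therefore functions $\dot I,\dot J\in\cS^{1+\gamma}$ with $\partial_\tau\dot I+\partial_Z\dot J=-d_2$.

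By (P5) there is a variation of $(u_\theta,u_z)$ in $\cM^{1+\gamma}$, independent of $\vartheta$, with these values of $\dot I,\dot J$ and with
\[
\int\delta u_z\,R\,dR=0,\qquad\dot\Pi=d_1,\qquad\dot S=-d_3,\qquad\dot K=-d_4/a .
\]
By the first condition its stream function is supported in the annulus, so it defines a mean correction of order $1+\gamma$. After adding it, $d_i\in\cS^{7/4+\gamma}$ for all $i$, and the other bounds persist.

\vskip6pt\noindent\emph{Step 5: the radial residual.}
By Lemma \ref{radial} and the bound on $d_1$, there is $\delta p\in\cM^{7/8+\gamma}$ with $\partial_r\delta p=-\bar\cE_r+\cM^{7/4+\gamma}$. Add it to the pressure. This changes $\cE_z$ by $\cM^{15/8+\gamma}$. An integration by parts shows that it leaves the four defects unchanged. We have now obtained \eqref{H} with $\gamma+\frac14$ in place of $\gamma$.

\vskip6pt\noindent
To start the induction, consider $(u_B,p_B)$. Its defects lie in $\cS^1$, by Lemma \ref{background} and because $K=0$ for $X\ge X_b$. Add the pulse of Lemma \ref{pulse}(b), whose flux cancels $-\mathcal DT$. Then \eqref{after1} and \eqref{after2} hold with $\gamma=0$, and Steps 3--5 give \eqref{H} with $\gamma=\frac14$.

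\subsection{Summation}
Return to physical units and set $\vartheta=t+r^\varrho$. The cycle with $\gamma=j/4$, $j\ge0$, adds a velocity ${\rm curl}\,\mathbf A_j+m_je_\theta$, with $m_j$ axisymmetric, and a pressure $p_j$. These are supported in the annulus. Their derivatives of order $k$ are $O(q^{hj/4-C_k})$, and so are those of the residual on $\{X\le X_b\}$ after that cycle. The exponent $C_k$ does not depend on $j$, because the phases and the derivatives \eqref{der} are fixed.

Let $\chi$ equal $1$ near $0$ and vanish on $[1,\infty)$, and put $\chi_j=\chi(q/\epsilon_j)$. Define
\[
u=u_B+\sum_j\big({\rm curl}(\chi_j\mathbf A_j)+\chi_jm_je_\theta\big),\qquad p=p_B+\sum_j\chi_jp_j .
\]
We choose $\epsilon_j\downarrow0$ so fast that the $j$-th term is defined on its support, is supported in $|x|<r_0/2$, has velocity at most $2^{-j-2}|u_B|$, and has derivatives of order $k\le j$ bounded by $2^{-j}q^{hj/4-C_k-1}$.

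The sums are locally finite, $\nabla\cdot u=0$, and $|u-u_B|\le\frac12|u_B|$. So $u$ has no zeros. Comparison with the flow after $j$ cycles, for $j$ arbitrarily large, shows that $\cR(u,p)$ is flat on $\{X\le X_b\}$. Together with Lemma \ref{background}, this proves (i). Property (iii) holds for small $r_0$, by (P1) and $F>0$.

Finally, $|u|\le Cq^{-A}\le C|t|^{-A}$. On the set $\{X\le X_a,\ |\eta|\le\frac12\}$, whose volume is comparable to $|t|^{1+D}$, we have $|u|\ge c|t|^{-A}$. Since $1+D-3A=-4h$, this gives (ii) and completes the proof of Theorem \ref{local}.

\section{Proof of Theorems \ref{main} and \ref{sharp}}

\subsection{Localization}
The change $u\mapsto\kappa u(x/\kappa,t)$ multiplies $\nu$ by $\kappa^2$, and $a,b$ by positive constants. It is therefore enough to prove Theorem \ref{main} for the viscosity of Theorem \ref{local}, with $\{|x|\le r_0\}\subset\mathcal O$ and $r_0<T_*$. We must localize in such a way that $G(u)$ remains smooth.

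Let $\delta=r_0^2-|x|^2$. Put $\omega=e^{-1/\delta}$ where $\delta>0$, and $\omega=0$ elsewhere. Let $\chi$ be a radial cutoff supported in $|x|<r_0$ and equal to $1$ near $|x|\le r_0/2$. For $|x|\ge r_0/2$, replace the stream function $\Psi_B$, which vanishes on the axis, the angular velocity $\Omega_B$ and the pressure by
\[
\chi\Psi_B+(1-\chi)s\omega,\qquad\chi\Omega_B+(1-\chi)\omega,\qquad\chi p .
\]
The new velocity is divergence-free. It has no zeros in $|x|<r_0$, because in the modified region its swirl is positive off the axis and its axial component is positive on the axis.

Near the sphere $|x|=r_0$ we have $u=\omega\mathbf v$, where all derivatives of $\mathbf v$ are bounded by powers of $1/\delta$. Since $\mathbf v_\theta=r$ and $\mathbf v_z=1-r^2/\delta^2$, we also have $|\mathbf v|\ge\delta/2$. Hence $|u|^{2\alpha}u=\omega^{2\alpha+1}|\mathbf v|^{2\alpha}\mathbf v$ extends smoothly by zero, and so does $|u|^{2\beta}u$.

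Next multiply $u$ and $p$ by a smooth function of time that vanishes for $t\le-r_0$, equals $e^{-1/(t+r_0)}$ just after $-r_0$, stays positive afterwards, and equals $1$ near $t=0$. All its positive powers are smooth, so $G(u)$ remains smooth.

The force $f=\cR(u,p)$ is now smooth on $\{t\le0\}\setminus\{(0,0)\}$ and vanishes to infinite order at the origin. It is therefore smooth on $\{t\le0\}$, and has a smooth compactly supported extension to $t>0$. We translate time by $T_*$. The growth rates are those of Theorem \ref{local}(ii). The energy bound follows from the energy identity, the inequality $G(u)\cdot u\ge\frac a2|u|^{2\alpha+2}-C|u|^2$ and Gronwall's lemma. This proves Theorem \ref{main}.

\subsection{The critical exponent}
For $\alpha>1$, global existence is \cite[Theorem 1.2]{MTT}. Let $\alpha<1$, and place the solution $u$ of Theorem \ref{main} inside the periodic box or the bounded domain. Replace $f$ by its Leray projection, which is smooth and belongs to $L^\infty(\mathbb R^+;\mathbf H)$. This changes only the pressure.

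Suppose that $\tilde u$ is a strong solution on $[0,T_*]$ with the same data. The symmetric matrix $DG(\xi)$ is bounded below by $a|\xi|^{2\alpha}-|b|(2\beta+1)|\xi|^{2\beta}\ge-C$. Hence, for $t<T_*$,
\[
\frac d{dt}\|\tilde u-u\|_2^2\le2\big(\|\nabla u\|_\infty+C\big)\|\tilde u-u\|_2^2,
\]
and so $\tilde u=u$ on $[0,T_*)$. But $\|\tilde u(t)\|_3$ is bounded, by the Sobolev inequality, whereas $\|u(t)\|_3\to\infty$. This contradiction proves Theorem \ref{sharp}.

\end{document}
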